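# Power savings for linear equations in primes and for the Gowers norms of the Möbius function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Gowers norm of the Möbius function is bounded, up to logarithms, by a fixed power of its $U^2$ norm. This holds over $\mathbb Z$ and over $\mathbb F_q[t]$ for every $q$. We deduce the asymptotic formula for primes in any linear system of finite complexity, with a power-saving error term. Over $\mathbb Z$ the power saving uses the recent zero-free half-plane for Dirichlet $L$-functions. With Davenport's classical estimate in its place, we obtain a short new proof of the Green–Tao–Ziegler theorem. We use no inverse theorem for the Gowers norms, no nilsequences and no transference principle.

## 1. Introduction

Let $R$ be $\mathbb Z$ or $\mathbb F_q[t]$, where $q$ is any prime power. Put $|a|=\#(R/aR)$ for $a\ne0$, $|0|=0$, and $[X]=\{a\in R:|a|\le X\}$. An element is *positive* if it is a positive integer or a monic polynomial. Primes $p$ are positive, and $\mu$ vanishes off the positive elements.

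Put $\Lambda(n)=\log|p|$ if $n$ is a unit times $p^j$ with $j\ge1$, and $\Lambda(n)=0$ otherwise. Over $\mathbb F_q[t]$, the expression $\log|b|$ means $\deg b$. Throughout, $L=\ln 3N$. We write $e(\xi n)$ for the value at $n$ of an additive character $\xi$ of $R$.

For finitely supported $f:R\to\mathbb C$ and $h\in R^s$, let
$$\Delta_yf(x)=f(x)\overline{f(x+y)},\qquad T_f(h)=\sum_x\Delta_{h_1}\cdots\Delta_{h_s}f(x),\qquad \|f\|_{U^s}^{2^s}=\sum_{h\in R^s}T_f(h).$$
The normalised Gowers norm is $\|f\|_{U^s[N]}=N^{-(s+1)/2^s}\|f1_{[N]}\|_{U^s}$.

The letter $c$ denotes a positive constant, which may change from line to line and depends only on the integer parameters $k,r,s,m,d$. Implied constants may also depend on $R$ and on implied constants in the hypotheses.

### Results

Our arithmetic input is a bound for *linear* exponential sums. Define
$$\eta(Y)=\sup_{X\ge Y}\ \sup_\xi\ \frac{(\ln 3X)^3}{X}\Big|\sum_{|n|\le X}\mu(n)e(\xi n)\Big|.$$
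By Parseval, $\eta(Y)\ge1/Y$. Over $\mathbb Z$, Davenport [D] proved that $\eta(Y)\ll_A(\ln 3Y)^{-A}$ for every $A$. In both rings we have the stronger bound
$$\eta(Y)\ll Y^{-c}.\tag{1}$$

* Over $\mathbb F_q[t]$, Bienvenu and Lê [BL] proved that the inner sum is $O_\varepsilon(X^{3/4+\varepsilon})$.
* Over $\mathbb Z$, Baker and Harman [BH] proved (1) provided that all Dirichlet $L$-functions are zero-free in a fixed half-plane $\Re s>\theta$ with $\theta<1$. The preprint [O] proves this with $\theta=7/8$.

**Theorem 1.** *For every $k\ge2$,*
$$\|\mu\|_{U^k[N]}\ll L^{O(1)}\,\|\mu\|_{U^2[N]}^{\,c}.$$
*Consequently, by (1), $\|\mu\|_{U^k[N]}\ll N^{-c}$.*

The next theorem sums over a *region*, defined in §2. Examples are $[N]^d$ and, over $\mathbb Z$, the lattice points of a convex subset of $[-N,N]^d$.

**Theorem 2.** *Let $m,d\ge2$ and $1\le K\le N$. Let $\psi_1,\dots,\psi_m:R^d\to R$ be affine-linear forms with $|\psi_i(0)|\le KN$, whose linear parts are pairwise linearly independent and have coefficients in $[K]$. Put*
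$$\mathfrak S=\prod_p\ \mathop{\mathbb E}_{x\in(R/pR)^d}\ \prod_{i=1}^m\frac{|p|}{|p|-1}1_{p\nmid\psi_i(x)}.$$
*Then for every region $\Omega\subseteq[N]^d$,*
$$\sum_{x\in\Omega}\prod_{i=1}^m\Lambda(\psi_i(x))=\mathfrak S\cdot\#\Omega+O\Big((KL)^{O(1)}N^d\,\eta\big(N^{1/(4m)}\big)^c\Big).$$
*Consequently, by (1), the error term is $O(K^{O(1)}N^{d-c})$.*

**Corollary 3.**

1. *For $m\ge3$, the $\Lambda$-weighted number of increasing $m$-term progressions in $\{1,\dots,N\}$ is $C_mN^2+O(N^{2-c})$, where $C_m>0$ is the Hardy–Littlewood constant.*
2. *Every reduced residue class modulo a positive integer $w$ contains a non-trivial $m$-term progression of primes of size $O_m(w^{O_m(1)})$.*
3. *Let $G_n=\{f\in\mathbb F_q[t]:\deg f<n\}$. For all $q$ and $k$, and every classical or non-classical polynomial $P:G_n\to\mathbb R/\mathbb Z$ of degree at most $k$,*
$$\sum_{f\in G_n}\mu(f)e^{2\pi iP(f)}\ll q^{(1-c)n}.$$

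Only the power savings over $\mathbb Z$, including parts 1 and 2 of the corollary, depend on [O]. Some such input is necessary for Theorem 1. Indeed, $\|\mu\|_{U^k[N]}\ll N^{-c}$ implies $\sum_{n\le N}\mu(n)\chi(n)\ll_\chi N^{1-c}$, and hence a zero-free half-plane.

### Previous results

**Over $\mathbb Z$.** Green, Tao and Ziegler [GT1, GT2, GTZ] proved that $\|\mu\|_{U^k[N]}=o(1)$, and proved Theorem 2 with error $o(N^d)$ for fixed $K$. Tao and Teräväinen [TT] obtained the saving $(\log\log N)^{-c}$. Leng [Le], using the quasipolynomial inverse theorem of Leng, Sah and Sawhney [LSS], saved any power of $\log N$. Quasipolynomial savings, of the shape $\exp(-(\log N)^c)$, are known relative to Siegel-corrected models [MTW, Te]. These arguments pass through the inverse theorem, and do not give a power saving even on GRH.

**Over $\mathbb F_q[t]$.** Following Bienvenu–Lê [BL] and Meilin [Me], Milićević and Ranđelović [MR] proved part 3 of Corollary 3 for classical polynomials in characteristic greater than $k$. In characteristic at least $k$, their result combines with inverse theorems to bound $\|\mu\|_{U^k}$. It gives a power saving for $k\le4$ by [GGMT, GP], and a saving $\exp(-n^c)$ for larger $k$ by [Mi].

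Geometric methods reach even Chowla and twin prime problems, but need $q$ large [SS, GWX]. Our results are confined to finite complexity, and hold for all $q$ and $k$.

### Method

We show that a large $U^{s+1}$ norm forces a large $U^s$ norm, with polynomial losses, for any function built from Type I and Type II sums. A Type II sum with inner coefficients $\beta$ leads to
$$\mathop{\mathbb E}_a\sum_{h\in R^s}T_\beta(h)\overline{T_f(ah)}.$$
We apply the circle method in the single variable $h_s$. Dilation by $a$ turns a frequency $\xi$ into $\xi/a$. Since $1/a$ is not a polynomial in $a$, repeated use of Cauchy–Schwarz shows that the minor arcs contribute little. The major arcs are controlled by the $U^s$ norm of $f$ along multiples of $a$. On average over $a$, this is in turn controlled by the ordinary $U^s$ norm.

The degree-lowering strategy is due to Peluse and Prendiville [PP]. Proposition 8 is a concatenation theorem in the sense of Tao and Ziegler [TZ], with no increase in the order of the norm. Lemma 5 is a higher-order form of the Turán–Kubilius inequality. Lemma 6 is a finitary relative of spectral results on strongly stationary systems [J, FH2]. Frantzikinakis and Host [FH1] used the inverse theorem to prove, qualitatively, that $U^2$-uniform multiplicative functions are $U^k$-uniform.

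## 2. Preliminaries

**Scales.** Let $\rho=2$ for $\mathbb Z$ and $\rho=q$ for $\mathbb F_q[t]$. A *scale* is a number $\rho^j$ with $j\ge0$ an integer. For a scale $A$, write $a\sim A$ if $A/\rho<|a|\le A$. There are $\asymp A$ such elements. For a scale $D\ge\rho$ there are $\gg D/\log D$ primes $p\sim D$, and $\mathbb E_{p\sim D}$ denotes the average over them. Representatives modulo $w$ are always chosen in $[\,|w|\,]$. We use the standard divisor bounds $\sum_{0<|n|\le X}\tau(n)^j\ll_j X(\ln3X)^{O_j(1)}$.

**Intervals and regions.** An *interval* is a finite set of consecutive integers in $\mathbb Z$, or a translate of some $[X]$, $X>0$, in $\mathbb F_q[t]$. The empty set is also an interval. Intervals are closed under intersection and under preimages by maps $x\mapsto y+ax$ with $a\ne0$. The set $\{a\sim A\}$ is a disjoint union of $O(1)$ intervals.

A *region* is a subset of $R^d$ that meets every axis-parallel line in an interval. Let $\Omega\subseteq[X]^d$ be a region, with $X\ge1$. Shifting one coordinate at a time gives
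$$\#\big(\Omega\,\triangle\,(\Omega+v)\big)\ll X^{d-1}\max_i|v_i|.\tag{2}$$
Averaging over shifts, we deduce that if $G$ is periodic modulo $w$, with mean $\mathbb EG$, then
$$\sum_{x\in\Omega}G(x)=\#\Omega\cdot\mathbb EG+O\big(|w|X^{d-1}\|G\|_\infty\big).\tag{3}$$

**A local estimate.** Let $\ell_1,\dots,\ell_j$ be affine forms over $R/pR$ with nonzero, pairwise independent linear parts. Any two vanish together with probability $|p|^{-2}$. Expanding the product therefore gives
$$\mathbb E\prod_{i=1}^j\big(|p|1_{\ell_i=0}-1\big)=\begin{cases}0,&j=1,\\ O_j(|p|^{j-2}),&j\ge2.\end{cases}\tag{4}$$

**Fourier analysis.** Give the dual group of $R$ its Haar probability measure. Put $\hat f(\xi)=\sum_nf(n)e(\xi n)$ and $\|f\|_{\mathcal W}=\int|\hat f|$. For an interval $J$ we have $\|1_J\|_{\mathcal W}\ll\log(2+\#J)$.

Let $\mathcal N(Y)$ be the set of $\xi$ such that $|\widehat{1_J}(\xi)|>Y$ for some interval $J$. Its measure is at most $1/Y$. Indeed, over $\mathbb Z$ such a $\xi$ is within $1/(2Y)$ of an integer. Over $\mathbb F_q[t]$ it annihilates the smallest subgroup $[X]$ with more than $Y$ elements.

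Define the major arcs by
$$\mathfrak M(Q,B)=\{\xi:\ w\xi\in\mathcal N(B/Q)\text{ for some }0<|w|\le Q\}.$$
Since $\xi\mapsto w\xi$ preserves measure,
$$\operatorname{meas}\mathfrak M(Q,B)\ll Q^2/B.\tag{5}$$

**Gowers norms.** We use the following standard facts; see [GT1, Appendix B]. The Gowers–Cauchy–Schwarz inequality states that
$$\Big|\sum_{x,h}\prod_{\omega\in\{0,1\}^s}f_\omega(x+\omega\cdot h)\Big|\le\prod_\omega\|f_\omega\|_{U^s}.$$
For $s\ge2$, the norm $U^s$ is invariant under multiplication by characters. Fourier inversion thus gives
$$\|gf\|_{U^s}\le\|g\|_{\mathcal W}\|f\|_{U^s}.\tag{6}$$
If $f$ is supported on $[X]$ with $X\ge1$, then Cauchy–Schwarz gives
$$\sum_{h\in R^r}|T_f(h)|\ll X^{r/2}\|f\|_{U^{r+1}}^{2^r}.\tag{7}$$

Write $\mathcal C$ for complex conjugation. Let $v=(v_1,\dots,v_r)$ range over a product of finite sets, and let $F_j$ be 1-bounded and independent of $v_j$. The box inequality is
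$$\Big|\mathop{\mathbb E}_vG(v)\prod_{j=1}^rF_j(v)\Big|^{2^r}\le\mathop{\mathbb E}_{v^0,v^1}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}G(v_1^{\omega_1},\dots,v_r^{\omega_r}).\tag{8}$$

Finally, $\sum_lT_g(al)=\sum_{y\bmod a}|\sum_{x\equiv y}g(x)|^2$ for $a\neq0$. This gives the following.

**Positivity.** *The sum of $T_f(h_1,\dots,h_s)$ over any one variable $h_i\in aR$, with the others fixed, is nonnegative.*

## 3. Averaging over dilations

Let $1\le A\ll N$. A *system of length $r$ at $(A,N)$* consists of 1-bounded functions $f_1,\dots,f_r$ supported on $|x|\ll N$, together with *slopes* $z_1,\dots,z_r\in R$ satisfying $|z_j|\ll N/A$. The slopes need not be distinct. Put
$$\Psi_a(x)=\prod_{j=1}^rf_j(x+az_j).$$
For $|a|\ll A$, all the $\Psi_a$ are supported on a common set $I=[O(N)]$. We call $a\mapsto N^{-1}\sum_x\Psi_a(x)$ the *correlation sequence* of the system.

**Lemma 4.** *For such a system, and any $g$ supported on $[A]\times I$,*
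$$\Big|\frac1{AN}\sum_{a,x}g(a,x)\Psi_a(x)\Big|^{2^r}\ll\frac1{A^{r+1}N}\sum_{u\in R^r}\Big|\sum_{a,x}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}g\Big(a+\omega\cdot u,\ x-\sum_j\omega_ju_jz_j\Big)\Big|.$$

*Proof.* Replace $(a,x)$ by $(a+\sum_jv_j,\ x-\sum_jv_jz_j)$ and average over $v\in[A]^r$. Only $O(AN)$ pairs $(a,x)$ contribute, and the argument of $f_j$ does not depend on $v_j$. Apply Hölder's inequality in $(a,x)$, and then (8). Finally, undo the shift by $v^0$ and put $u=v^1-v^0$. Each value of $u$ occurs with probability $O(A^{-r})$. ∎

The next lemma lets us assume that $a$ has a prime factor of a prescribed small size.

**Lemma 5.** *Let $A$ and $D\ge\rho$ be scales with $D^{2^{r+2}+1}\le A$. Let $G$ be a linear combination of correlation sequences of systems of length $r$ at $(A,N)$, with coefficients of total absolute value $O(1)$. Suppose that $S:R\setminus\{0\}\to[0,\infty)$, and that $G(a)\ge0$ and $S(a)\asymp G(a)$ for $a\sim A$. Then*
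$$\mathop{\mathbb E}_{a\sim A}S(a)\ll D^{-c}+\max_{A'\in\{A/D,\ \rho A/D\}}\ \mathop{\mathbb E}_{w\sim A'}\mathop{\mathbb E}_{p\sim D}S(pw).$$

*Proof.* Put $\nu(a)=\mathbb E_{p\sim D}|p|1_{p\mid a}$ and $\nu_0=(\nu-1)1_{a\sim A}$. We claim that
$$\|\nu_0\|_{U^{r+1}}^{2^{r+1}}\ll A^{r+2}D^{-1/2}.\tag{9}$$
By the triangle inequality, it suffices to treat $(\nu-1)1_J$ for an interval $J\subseteq[A]$. We must then bound the average, over tuples of primes $p_\omega\sim D$, of
$$\sum_{(a,u)\in\Omega}\ \prod_{\omega\in\{0,1\}^{r+1}}\big(|p_\omega|1_{p_\omega\mid a+\omega\cdot u}-1\big).$$
Here $\Omega\subseteq[2A]^{r+2}$ is the region where every $a+\omega\cdot u$ lies in $J$. By (3), replacing the summand by its mean costs $O(D^{2^{r+2}}A^{r+1})$, which is acceptable.

The mean factors over the distinct primes. The forms $a+\omega\cdot u$ are pairwise independent modulo every prime, so (4) applies. Partition the indices $\omega$ according to which $p_\omega$ coincide. A partition with a singleton block contributes zero. For any other partition, multiply its probability by the bound (4). A block of size $j\ge2$ then contributes a factor
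$$\ll(D/\log D)^{1-j}D^{j-2}\ll D^{-1/2}.$$
This proves (9).

Apply Lemma 4 with $g(a,x)=\nu_0(a)1_I(x)$. Its right side is $\ll A^{-r-1}\sum_u|T_{\nu_0}(u)|\ll D^{-1/4}$, by (7) and (9). Hence
$$\frac1A\sum_{a\sim A}G(a)=\frac1A\mathop{\mathbb E}_{p\sim D}|p|\sum_{w:\ pw\sim A}G(pw)+O(D^{-c}).$$
Every $w$ in this sum satisfies $w\sim A/D$ or $w\sim\rho A/D$. Since $S\ge0$, the lemma follows. ∎

Given a system, a character $\xi$ and $0<|a|\ll A$, define
$$\pi_a(x)=\frac{|a|}N\sum_b\Psi_a(x+ab)e(\xi b),\qquad\sigma_a(\xi)=\mathop{\mathbb E}_{x\bmod a}|\pi_a(x)|^2.$$
We have $\pi_a\ll1$ and $\pi_a(x+al)=e(-\xi l)\pi_a(x)$, so $\sigma_a$ is well defined. Expanding the square gives
$$\sigma_a(\xi)=\frac1N\sum_x\Psi_a(x)\overline{\pi_a(x)}=\frac{|a|}{N^2}\sum_lT_{\Psi_a}(al)e(-\xi l).\tag{10}$$

**Lemma 6.** *Let $D\ge\rho$ be a scale, $Q=D^{2^{r+1}}$, $N\gg Q$ and $B\asymp N/D$. Every system of length $r$ at $(D,N)$ satisfies:*

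*(i) $\ \mathbb E_{p\sim D}\,\sigma_p(\xi)\ll D^{-c}$ for all $\xi\notin\mathfrak M(Q,B)$;*

*(ii) $\ \mathbb E_{p\sim D}\Big|\sigma_p(0)-\big|N^{-1}\sum_x\Psi_p(x)\big|^2\Big|\ll D^{-c}$.*

*Proof.* In case (i), put $g_p=\overline{\pi_p}$.

In case (ii), take $\xi=0$. Then $\pi_p$ is periodic modulo $p$, with mean $N^{-1}\sum_x\Psi_p(x)$. The difference in (ii) is the variance of $\pi_p$, and so is nonnegative. Put $g_p=\overline{\pi_p}-\mathbb E\,\overline{\pi_p}$.

In both cases $g_p\ll1$, and by (10) the quantity to be bounded is
$$\mathop{\mathbb E}_{p\sim D}\frac1N\sum_xg_p(x)\Psi_p(x).$$
Let $g(a,x)=g_a(x)1_I(x)$ if $a\sim D$ is prime, and $g(a,x)=0$ otherwise. We show that the right side of Lemma 4 is $O(1/D)$. The quantity to be bounded is then $O(D^{-1/2^r}\log D)$, as required.

Write $a_\omega=a+\omega\cdot u$, and consider the polynomial
$$P(a,u)=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\prod_{\omega'\ne\omega}a_{\omega'}.$$
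It is nonzero in every characteristic, because $P(0,u)=\prod_{\omega\ne0}\omega\cdot u$. By the Schwartz–Zippel lemma, only $O(D^r)$ tuples $(a,u)\in[2D]^{r+1}$ have $P=0$ or have two equal $a_\omega$. These contribute $O(1/D)$.

For the remaining tuples we may assume that the $a_\omega$ are distinct primes $\sim D$. The sum over $x$ is then $\sum_{x\in J}\Gamma(x)$, where $J\subseteq I$ is an interval and
$$\Gamma(x)=\prod_\omega\mathcal C^{|\omega|}g_{a_\omega}\Big(x-\sum_j\omega_ju_jz_j\Big).$$
It suffices to show that this sum is $O(N/D)$. Put $w=\prod_\omega a_\omega$, so that $|w|\le D^{2^r}$.

In case (i), we have $g_p(x+pl)=e(\xi l)g_p(x)$, and hence
$$\Gamma(x+wl)=e(P\xi\, l)\,\Gamma(x).$$
Since $0<|P|\le2^rD^{2^r-1}\le Q$, we have $P\xi\notin\mathcal N(B/Q)$. Splitting $J$ into classes modulo $w$ gives $\sum_J\Gamma\ll|w|B/Q\ll N/D$.

In case (ii), $\Gamma$ is periodic modulo $w$, and has mean zero by the Chinese remainder theorem. So (3) gives $\sum_J\Gamma\ll|w|\ll N/D$. ∎

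We now extend both estimates to dilations of arbitrary size.

**Proposition 7 (minor arcs).** *For each $r$ there is $C=C(r)$ with the following property. Let $A$ and $D\ge\rho$ be scales, put $B=N/A$, and suppose that $D^C\le\min(A,B)$. Then every system of length $r$ at $(A,N)$ satisfies*
$$\mathop{\mathbb E}_{a\sim A}\sigma_a(\xi)\ll D^{-c}\qquad\text{for all }\xi\notin\mathfrak M(D^C,B).$$

*Proof.* By (10), for $a\sim A$,
$$\frac A{|a|}\sigma_a(\xi)=\frac1B\sum_{|l|\ll B}e(-\xi l)\,\frac1N\sum_x\prod_jf_j(x+az_j)\overline{f_j(x+a(z_j+l))}.$$
So Lemma 5 applies, with length $2r$ and $S(a)=\sigma_a(\xi)$. It remains to bound $\mathbb E_{p\sim D}\,\sigma_{pw}(\xi)$ for $|w|\asymp A/D$.

For each representative $y$ modulo $w$, the functions $x\mapsto f_j(y+wx)$ and the same slopes $z_j$ form a system at $(D,N/|w|)$. Mark its associated quantities with a superscript $y$. Then $\pi_{pw}(y+wx)=\pi_p^y(x)$, so
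$$\sigma_{pw}(\xi)=\mathop{\mathbb E}_{y\bmod w}\sigma_p^y(\xi).$$
Since $N/|w|\asymp BD$, Lemma 6(i) completes the proof. ∎

For $s\ge2$ and a 1-bounded function $f$ supported on $|x|\ll N$, define
$$S_f(a)=\frac{|a|^s}{N^{s+1}}\sum_{h\in R^s}T_f(ah)\qquad(a\ne0).$$
Clearly $S_f(a)\ll1$ when $|a|\ll N$. By positivity, and since $s\ge2$, we may enlarge the range of one variable at a time from $aR$ to $R$. This gives
$$0\le S_f(a)\le|a|^sS_f(1).\tag{11}$$
The next result removes most of the loss $|a|^s$ on average.

**Proposition 8 (concatenation).** *Let $s\ge2$, and let $f$ be 1-bounded and supported on $[N]$. For every scale $A$ and every $1\le Z\le N/A$,*
$$\mathop{\mathbb E}_{a\sim A}S_f(a)\ll L^{O(1)}\Big(Z^{-c}+Z^s\|f\|_{U^s[N]}^{2^s}\Big).$$

*Proof.* Let $C$ be large in terms of $s$.

*Step 1: a small prime.* Let $D\ge\rho$ be a scale. We claim that if $N\gg D^C$, and $f$ is 1-bounded and supported on $|x|\ll N$, then
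$$\mathop{\mathbb E}_{p\sim D}|S_f(p)-S_f(1)|\ll D^{-c}.\tag{12}$$
Interpolate between the two terms using
$$S_i=\frac{|p|^i}{N^{s+1}}\sum_hT_f(ph_1,\dots,ph_i,h_{i+1},\dots,h_s),\qquad0\le i\le s.$$
Fix $i\ge1$ and $(h_j)_{j\ne i}$, and put
$$\Psi_a=\Delta_{ah_1}\cdots\Delta_{ah_{i-1}}\big(\Delta_{h_{i+1}}\cdots\Delta_{h_s}f\big).$$
For $p\sim D$, the function $\Psi_p$ vanishes unless $|h_j|\ll N/D$ for $j<i$ and $|h_j|\ll N$ for $j>i$. There are $O(N^{s-1}D^{1-i})$ such tuples, and each defines a system of length $2^{i-1}$ at $(D,N)$. By (10),
$$S_i-S_{i-1}=\frac{|p|^{i-1}}{N^{s-1}}\sum_{(h_j)_{j\ne i}}\Big(\sigma_p(0)-\Big|\frac1N\sum_x\Psi_p(x)\Big|^2\Big).$$
Lemma 6(ii) now gives (12).

*Step 2: lowering the scale.* Write $M(A)=\mathbb E_{a\sim A}S_f(a)$ and $X=\min(A,N/A)$. Suppose that $X$ exceeds a large constant, and let $D$ be the largest scale with $D^C\le X$. For $a\sim A$,
$$\Big(\frac A{|a|}\Big)^sS_f(a)=\Big(\frac AN\Big)^s\sum_{|h_1|,\dots,|h_s|\ll N/A}\frac{T_f(ah)}N.$$
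So Lemma 5 applies, with length $2^s$.

For $|w|\asymp A/D$, put $f^y(x)=f(y+wx)$, and normalise $S_{f^y}$ with $N/|w|$ in place of $N$. Then $S_f(aw)=\mathbb E_{y\bmod w}S_{f^y}(a)$ for every $a\ne0$. By (12),
$$\mathop{\mathbb E}_{p\sim D}S_f(pw)=S_f(w)+O(D^{-c}).$$
Lemma 5 therefore yields
$$M(A)\ll X^{-c}+M(A')\quad\text{for some scale }A'\le AX^{-c}.\tag{13}$$

*Step 3: iteration.* We may assume that $Z$ is large, since $M(A)\ll1$. Apply (13) repeatedly until the scale is at most $Z$. At every step, $X\ge Z$.

While $A>\sqrt N$, each step multiplies $\log(N/A)$ by at least $1+c$. After that, each step multiplies $\log A$ by at most $1-c$. So there are $O(\log 2L)$ steps, and the implied constants accumulate to $L^{O(1)}$. At the final scale, (11) bounds $M$ by $Z^sS_f(1)=Z^s\|f\|_{U^s[N]}^{2^s}$. ∎

## 4. Degree lowering

Let $H\ge1$ and $1\le V\le N$. A function $F$ supported on $0<|n|\le N$ is *$(H,V)$-decomposable* if $|F|\le H$ and, on that range, $F$ is a sum of at most $H$ convolutions $\sum_{ab=n}\alpha(a)\beta(b)$ of the following kind.

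The function $\alpha$ is supported on $0<|a|\le N/V$ and satisfies $\sum_{a\sim A}|\alpha(a)|^2\le H^2A$ for every scale $A$. The function $\beta$ is finitely supported, with $\beta(0)=0$. In addition, one of the following holds:

* **Type I:** $\|\beta\|_{\mathcal W}\le1$.
* **Type II:** $|\beta|\le1$, and $\alpha$ is supported on $|a|\ge V$.

**Theorem 9.** *If $F$ is $(H,V)$-decomposable, then for every $k\ge2$,*
$$\|F\|_{U^k[N]}\ll(HL)^{O(1)}\big(\|F\|_{U^2[N]}+V^{-1}\big)^c.$$

We first record that dual functions can be restricted to the multiples of $a$ without loss.

**Lemma 10.** *Let $s\ge2$, $0<|a|\ll N$ and $B\asymp N/|a|$. For $\omega\in\{0,1\}^s\setminus\{0\}$, let $f_\omega$ be 1-bounded and supported on $[N]$. Then for every finitely supported $g$,*
$$\frac1{BN^s}\Big|\sum_bg(b)\sum_{h\in R^s}\prod_{\omega\ne0}f_\omega(ab+\omega\cdot h)\Big|\ll B^{-(s+1)/2^s}\|g\|_{U^s}.$$

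*Proof.* Write $h=y+ah'$, where $y$ runs over the $|a|^s$ residue classes. For fixed $y$, apply Gowers–Cauchy–Schwarz in $(b,h')$ to $g$ and the functions $b\mapsto f_\omega(ab+\omega\cdot y)$. Each of the latter is supported on an interval of size $O(B)$, and so has $U^s$ norm $O(B^{(s+1)/2^s})$. Summing over $y$ gives the result. ∎

*Proof of Theorem 9.* Put $f=F/H$ and $\delta_s=\|f\|_{U^s[N]}^{2^s}\ll1$. Fix $s\ge2$ and let $\varepsilon=\delta_s+1/V$. By induction, it suffices to show that
$$\delta_{s+1}\ll(HL)^{O(1)}\varepsilon^c.$$
We may assume that $\varepsilon$ is smaller than a suitable constant. In particular, $V$ is large.

We have $N\delta_{s+1}=\sum_nf(n)\Phi(n)$, where
$$\Phi(n)=N^{-s-1}\sum_{h\in R^{s+1}}\prod_{\omega\ne0}\mathcal C^{|\omega|}f(n+\omega\cdot h).$$
Insert the decomposition of $F$ for the factor $f(n)$, and split $a$ into $O(L)$ ranges $a\sim A$. Fix one convolution and one range, and put $B=N/A$. Then $B\ge V/\rho$, and in the Type II case also $A\ge V$. Put
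$$E(a)=\frac1B\sum_{|b|\le N/|a|}\beta(b)\Phi(ab).$$
By Cauchy–Schwarz and Hölder, it suffices to prove that
$$\mathop{\mathbb E}_{a\sim A}|E(a)|^{2^s}\ll L^{O(1)}\varepsilon^c.\tag{14}$$

Apply Proposition 8 with $Z=\varepsilon^{-1/(2s)}\le V^{1/4}\le B$. It gives a constant $c_1=c_1(s)\in(0,1]$ such that
$$\mathop{\mathbb E}_{a\sim A}S_f(a)\ll L^{O(1)}\varepsilon^{c_1}.\tag{15}$$

In the definition of $\Phi$, single out the variable $y=h_{s+1}$. This gives
$$E(a)=\frac1{BN^{s+1}}\sum_{|y|\le2N}\sum_bg_y(b)\sum_{h\in R^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}\mathcal C^{|\omega|}\Delta_yf(ab+\omega\cdot h),$$
where $g_y(b)=1_{|b|\le N/|a|}\,\beta(b)\overline{f(y+ab)}$. By Lemma 10 and Hölder's inequality,
$$|E(a)|^{2^s}\ll\frac1{NB^{s+1}}\sum_{|y|\le2N}\|g_y\|_{U^s}^{2^s}.\tag{16}$$

*Type I.* By (6), $\|g_y\|_{U^s}\ll L\|f(y+a\,\cdot)\|_{U^s}$. The last norm depends only on $y\bmod a$, and each class occurs $O(B)$ times in (16). Moreover,
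$$\sum_{y\bmod a}\|f(y+a\,\cdot)\|_{U^s}^{2^s}=\sum_{h\in R^s}T_f(ah)\asymp NB^sS_f(a).$$
Thus $|E(a)|^{2^s}\ll L^{2^s}S_f(a)$, and (14) follows from (15).

*Type II.* We may truncate $\beta$ to $[\rho B]$ without changing $E(a)$. In (16), use (6) to remove the cutoff $|b|\le N/|a|$. Then extend the sum to all $y\in R$ and expand the norm. We obtain $|E(a)|^{2^s}\ll L^{2^s}\Theta(a)$, where
$$\Theta(a)=\frac1{NB^{s+1}}\sum_{h\in R^s}T_\beta(h)\overline{T_f(ah)}.$$

Write $h=(u,l)$ with $u\in R^{s-1}$, and put $\gamma_u=\Delta_{u_1}\cdots\Delta_{u_{s-1}}\beta$. Only $u\in[2\rho B]^{s-1}$ contribute. For each such $u$, the functions $\Psi_a=\Delta_{au_1}\cdots\Delta_{au_{s-1}}f$ come from a system of length $2^{s-1}$ at $(A,N)$. For all other $u$ they vanish when $a\sim A$. Denote the associated $\sigma_a$ by $\sigma_{a,u}$.

We have $|\widehat{\gamma_u}(\xi)|^2=\sum_lT_\beta(u,l)e(-\xi l)$. So (10) and Parseval give
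$$\Theta(a)\ll B^{-s}\sum_u\int|\widehat{\gamma_u}(\xi)|^2\,\sigma_{a,u}(\xi)\,d\xi.\tag{17}$$

Let $C=C(2^{s-1})$ be the constant of Proposition 7, and let $D$ be the largest scale with $D^C\le\varepsilon^{-c_1/4}$. Then $D\ge\rho$ and $D^C\le V^{1/4}\le\min(A,B)$. Put $\mathfrak M=\mathfrak M(D^C,B)$. This set does not depend on $a$ or $u$.

Outside $\mathfrak M$, Proposition 7 gives $\mathbb E_{a\sim A}\,\sigma_{a,u}(\xi)\ll D^{-c}$. Also $\int|\widehat{\gamma_u}|^2\ll B$, and there are $O(B^{s-1})$ values of $u$. So the complement of $\mathfrak M$ contributes $O(D^{-c})$ to the average of (17).

On $\mathfrak M$ we use $|\widehat{\gamma_u}|^2\ll B^2$. Since $s\ge2$, positivity shows that $\sum_uT_f(au,al)\ge0$ for every $l$. Therefore
$$\sum_u\sigma_{a,u}(\xi)=\frac{|a|}{N^2}\sum_le(-\xi l)\sum_uT_f(au,al)\le\frac{|a|}{N^2}\sum_{h\in R^s}T_f(ah)\ll B^{s-1}S_f(a).$$
By (5), the set $\mathfrak M$ contributes $O(D^{2C}S_f(a))$ to (17). Using (15), we conclude that
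$$\mathop{\mathbb E}_{a\sim A}\Theta(a)\ll D^{-c}+L^{O(1)}D^{2C}\varepsilon^{c_1}\ll L^{O(1)}\varepsilon^c.$$
This proves (14). ∎

*Proof of Theorem 1.* Let $V=N^{1/3}$, $\mu_\le=\mu1_{[V]}$ and $\mu_>=\mu-\mu_\le$. Let $\mathbf 1$ be the indicator of the positive elements. Vaughan's identity reads
$$\mu=2\mu_\le-(\mu_\le*\mu_\le)*\mathbf 1+(\mu_>*\mathbf 1)*\mu_>.$$
On $[N]$, its three terms have the required form.

* The first is of Type I, with $\beta=1_{\{1\}}$.
* The second is of Type I after rescaling, because $\mu_\le*\mu_\le$ is supported on $[N/V]$ and $\|\mathbf 1\cdot1_{[N]}\|_{\mathcal W}\ll L^2$.
* The third is of Type II, with $\beta=\mu_>1_{[N]}$ and $\alpha=(\mu_>*\mathbf 1)1_{[N/V]}$.

By the divisor bounds, $\mu1_{[N]}$ is $(H,V)$-decomposable with $H\ll L^{O(1)}$. Trivially $\|\mu\|_{U^2[N]}^4\ge N^{-3}$, so the term $V^{-1}$ in Theorem 9 can be absorbed by decreasing $c$. This proves the first assertion.

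By Parseval, $\|\mu\|_{U^2[N]}^4=N^{-3}\int|\widehat{\mu1_{[N]}}|^4\ll\eta(N)^2$. Hence
$$\|\mu\|_{U^k[N]}\ll L^{O(1)}\eta(N)^c,\tag{18}$$
and the second assertion follows from (1). ∎

## 5. Linear equations in primes

We now prove Theorem 2. Put $N'=(d+1)KN$, so that each $\psi_i$ maps $[N]^d$ into $[N']$. Each value is taken $O(N^{d-1})$ times. Put $Y=N^{1/(4m)}$ and $\eta=\eta(Y)$, so that $1/Y\le\eta\ll1$.

We need a quantitative form of the generalised von Neumann theorem of [GT1].

**Lemma 11.** *If $f_1,\dots,f_m$ are 1-bounded and supported on $[N']$, then*
$$\frac1{N^d}\Big|\sum_{x\in\Omega}\prod_if_i(\psi_i(x))\Big|\ll K^{O(1)}\min_i\|f_i\|_{U^m[N']}^{1/2}.$$

*Proof.* By symmetry it suffices to treat $i=1$, and we may assume $f_1\neq0$. Let $r=m-1$, and write $\dot\psi_j$ for the linear part of $\psi_j$. For each $j\ge2$, a nonzero $2\times2$ minor of $(\dot\psi_1,\dot\psi_j)$ provides $v_j\in[K]^d$ with $\dot\psi_j(v_j)=0$ and $w_j:=\dot\psi_1(v_j)\ne0$.

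Let $0<\varepsilon\le1$ and $X=\varepsilon N/K$. In the summand, replace $x$ by $x+\sum_{j\ge2}u_jv_j$, and average over $u\in[X]^r$. By (2), this changes the normalised sum by $O(\varepsilon)$.

For $j\ge2$, the factor $f_j$ is independent of $u_j$. Apply Hölder's inequality in $x$, and then (8). The right side of (8) is a nonnegative function of $\psi_1(x)$, so we may extend the sum to all values of $\psi_1(x)$ in $R$. The $2^r$-th power of the modulus of the new normalised sum is therefore
$$\ll\frac1N\mathop{\mathbb E}_{u^0,u^1}T_{f_1}\Big(\big(w_j(u_j^1-u_j^0)\big)_j\Big)\ll\frac1{NX^r}\sum_{h\in R^r}|T_{f_1}(h)|\ll\frac{K^{O(1)}}{\varepsilon^r}\|f_1\|_{U^m[N']}^{2^r},$$
by (7). Take $\varepsilon=\min\big(1,\|f_1\|_{U^m[N']}^{1/2}\big)$. ∎

For $n\ne0$ we have $\Lambda(n)=-\sum_{b\mid n}\mu(b)\log|b|$. We compare $\Lambda$ with the periodic function
$$\Lambda^\sharp(n)=-\sum_{b\mid n,\ |b|\le Y}\mu(b)\log|b|.$$
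On $[N']$, both functions are $O(YL)$, and both are $O(L\tau(n))$ when $n\ne0$.

### Step 1: uniformity of the difference

Let
$$\Phi(n)=(N')^{-m}\sum_{h\in R^m}\prod_{\omega\ne0}f_\omega(n+\omega\cdot h),$$
where the $f_\omega$ are 1-bounded and supported on $[N']$. Then $\Phi\ll1$, and
$$\sum_{0<|n|\le N'}(\Lambda-\Lambda^\sharp)(n)\Phi(n)=-\sum_{0<|a|<N'/Y}\ \sum_{Y<|b|\le N'/|a|}\mu(b)\log|b|\,\Phi(ab).$$
Fix $a$ and put $B=N'/|a|>Y$. By partial summation, the weight $1_{Y<|b|\le B}\log|b|$ is a combination of indicators $1_{[X]}$, $X\le B$, with coefficients of total size $O(L)$. So its $\mathcal W$-norm is $O(L^2)$.

By Lemma 10, (6) and (18), the inner sum is $\ll BL^2\|\mu\|_{U^m[B]}\ll BL^{O(1)}\eta^c$. Summing over $a$ gives
$$\sum_{0<|n|\le N'}(\Lambda-\Lambda^\sharp)(n)\Phi(n)\ll N'L^{O(1)}\eta^c.\tag{19}$$

Let $Z\ge1$ be a parameter. Restrict $\Lambda-\Lambda^\sharp$ to those $0<|n|\le N'$ with $\tau(n)\le Z$, and divide by a suitable constant multiple of $ZL$. This gives a 1-bounded function $f$.

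Apply (19) with $f_\omega=\mathcal C^{|\omega|}f$. By the divisor bounds, the terms with $\tau(n)>Z$ contribute $O_j(N'L^{O_j(1)}Z^{-j})$ for any fixed $j$. Hence
$$\|f\|_{U^m[N']}^{2^m}\ll_jL^{O_j(1)}(\eta^c+Z^{-j}).$$
Taking $j=(m+1)2^{m+1}$, we obtain
$$\|f\|_{U^m[N']}^{1/2}\ll L^{O(1)}\big(\eta^c+Z^{-m-1}\big).\tag{20}$$

### Step 2: replacing $\Lambda$ by $\Lambda^\sharp$

We split the sum
$$\sum_{x\in\Omega}\Big(\prod_i\Lambda(\psi_i(x))-\prod_i\Lambda^\sharp(\psi_i(x))\Big)$$
into three parts.

* The points where some $\psi_i(x)=0$ contribute $O(N^{d-1}(YL)^m)$.
* The other points where some $\tau(\psi_i(x))>Z$ contribute
$$\ll\frac{L^m}Z\sum_i\sum_{x\in\Omega:\ \psi_i(x)\ne0}\tau(\psi_i(x))^{m+1}\ll\frac{KL^{O(1)}N^d}Z.$$
* On the remaining points, telescope the difference of the products, and apply Lemma 11 and (20). These points contribute $\ll(KL)^{O(1)}N^dZ^m(\eta^c+Z^{-m-1})$.

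Take $Z=1+\eta^{-c'}$, with $c'>0$ small in terms of $m$. The total is then $O((KL)^{O(1)}N^d\eta^c)$.

### Step 3: the main term

Expand each $\Lambda^\sharp$ and apply (3) to each of the $O(Y^m)$ resulting terms, whose moduli have norm at most $Y^m$. This gives
$$\sum_{x\in\Omega}\prod_i\Lambda^\sharp(\psi_i(x))=\mathfrak S^\sharp\cdot\#\Omega+O(Y^{2m}L^mN^{d-1}),$$
where $\mathfrak S^\sharp$ is the mean of the summand. The error is acceptable, since $Y^{2m}=N^{1/2}$. It remains to compare $\mathfrak S^\sharp$ with $\mathfrak S$.

For positive squarefree $w$, put $\mathfrak c_w(n)=\prod_{p\mid w}(|p|1_{p\mid n}-1)$ and $\varphi(w)=\prod_{p\mid w}(|p|-1)$. For squarefree $b$ we have $|b|1_{b\mid n}=\sum_{w\mid b}\mathfrak c_w(n)$. Therefore
$$\Lambda^\sharp=\sum_w\lambda(w)\mathfrak c_w,\qquad\lambda(w)=-\sum_{w\mid b,\ |b|\le Y}\frac{\mu(b)\log|b|}{|b|}\ll\frac{L^2}{|w|}.$$

The function $1_{w\mid b}$ is an average of additive characters. So for $X\ge Y$,
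$$\Big|\sum_{w\mid b,\ |b|\le X}\mu(b)\Big|\le\frac{\eta X}{(\ln3X)^3}.$$
By partial summation, the series for $\lambda(w)$ converges when extended to all $b$ in order of norm, and its tail is $O(\eta)$. To evaluate the full series, differentiate the identity
$$\sum_{w\mid b}\frac{\mu(b)}{|b|^u}=\frac{\mu(w)}{\zeta_R(u)}\prod_{p\mid w}\frac1{|p|^u-1}\qquad(u>1),$$
and let $u\to1^+$, using Abel's theorem. Here $\zeta_R$ is the Riemann zeta function over $\mathbb Z$, and is $(1-q^{1-u})^{-1}$ over $\mathbb F_q[t]$. In both cases we obtain, uniformly in $w$,
$$\lambda(w)=\frac{\mu(w)}{\varphi(w)}+O(\eta).\tag{21}$$

For a tuple $\mathbf w=(w_1,\dots,w_m)$ of positive squarefree elements, let $\kappa(\mathbf w)$ be the mean of $\prod_i\mathfrak c_{w_i}(\psi_i(x))/\varphi(w_i)$. It factors over primes by the Chinese remainder theorem. We claim that
$$\sum_{\mathbf w}|\kappa(\mathbf w)|\,|\operatorname{lcm}\mathbf w|^{1/2}\ll K^{O(1)}.\tag{22}$$

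Choose a nonzero $2\times2$ minor for each pair of forms, and let $\mathfrak d$ be the product of these minors. Then $|\mathfrak d|\ll K^{O(1)}$. If $p\nmid\mathfrak d$, the Euler factor of (22) is $1+O(|p|^{-3/2})$, by (4). If $p\mid\mathfrak d$, it is at most $2^m|p|^{1/2}\le|p|^{m+1}$, since $|\mathfrak c_p|\le\varphi(p)$. This proves (22).

We have $1-\mathfrak c_p(n)/\varphi(p)=\frac{|p|}{|p|-1}1_{p\nmid n}$. Hence, with absolute convergence,
$$\mathfrak S=\sum_{\mathbf w}\kappa(\mathbf w)\prod_i\mu(w_i),\qquad\mathfrak S^\sharp=\sum_{\mathbf w}\kappa(\mathbf w)\prod_i\varphi(w_i)\lambda(w_i).$$
When $|\operatorname{lcm}\mathbf w|\le\eta^{-1/2}$, (21) gives $\varphi(w_i)\lambda(w_i)=\mu(w_i)+O(\eta^{1/2})$. For the other tuples we use $\varphi(w_i)\lambda(w_i)\ll L^2$. By (22),
$$\mathfrak S^\sharp-\mathfrak S\ll(KL)^{O(1)}\eta^{1/4}.$$
This completes the proof of Theorem 2. ∎

*Proof of Corollary 3.* For part 1, apply Theorem 2 to the forms $x_1+ix_2$, $0\le i<m$, on the triangle $x_1,x_2\ge1$, $x_1+(m-1)x_2\le N$.

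For part 2, let $1\le b\le w$ be coprime to $w$. Take the forms $b+w(x_1+ix_2)$, $0\le i<m$, on $\{1,\dots,N\}^2$, with $K=mw$. The local factors at $p\mid w$ are at least 1. The others equal those for unrestricted progressions, which are positive and $1+O(p^{-2})$. So $\mathfrak S\gg_m1$. Proper prime powers contribute $O(N(wN)^{1/2}L^m)$. The main term therefore dominates once $N\ge Cw^C$, for a suitable $C=C(m)$.

For part 3, the $(k+1)$-fold differences of $P$ vanish. So multiplication by $e^{2\pi iP}$ preserves the $U^{k+1}$ norm on the finite group $G_n=[q^{n-1}]$. The normalised norm dominates the modulus of the mean, and Theorem 1 applies. The same bound holds for the unit-invariant Möbius function of [MR], which is a sum of $q-1$ dilates of ours. ∎
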